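\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}
\title{On the spectral gap of the Fleming--Viot particle system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ Brownian particles, possibly with a gradient drift, in a bounded smooth domain, where a particle that reaches the boundary jumps onto one of the others. We prove that the spectral gap of this diffusion with jump boundary is $\lambda_1-\lambda_0-c_*/N+o(1/N)$. Here $\lambda_0<\lambda_1$ are the lowest Dirichlet eigenvalues and $c_*$ is given explicitly by the eigenfunctions. We also show that the empirical measure has a total variation cutoff at time $\log N/(2(\lambda_1-\lambda_0))$, with a bounded window. No convexity, weak interaction or metastability is assumed.
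\end{abstract}

\maketitle

\section{Introduction and Notation}
A diffusion with jump boundary moves in a bounded domain $D\subset\mathbb{R}^d$ and is put back into $D$, according to a jump distribution, whenever it reaches $\partial D$. The relation between its spectral gap and the Dirichlet eigenvalues $\lambda_0<\lambda_1\le\dots$ is the theme of \cite{GK}, \cite{BaP1}, \cite{BaP2}, \cite{LLR} and of the work \cite{KW} of Kolb and W\"ubker, which is our starting point. For example, the gap of a symmetric diffusion equals $\lambda_1$ if the jump distribution is the quasi-stationary distribution $\rho$ (see \cite[Theorem 1]{BaP1} and \cite[Section 3]{KW}).

We determine this relation for the Fleming--Viot system of Burdzy, Ho{\l}yst and March \cite{BHM}, in which the process produces its own jump distribution. There are $N$ particles diffusing independently in $D$, and a particle that hits $\partial D$ jumps to the position of another one, chosen uniformly. This is a non-reversible diffusion with jump boundary in $D^N$, and it is the standard particle method for sampling $\rho$.

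The approximation error of the empirical measure is by now well understood; see \cite{V2}, \cite{CDGR} and, for bounds that are uniform in time, \cite{CCJS} and the references there. These bounds do not tend to zero as $t\to\infty$ with $N$ fixed, so they do not control the spectral gap $\gamma_N$. Convergence rates independent of $N$ have been obtained by coupling when the interaction is weak: by Cloez and Thai \cite{CT1} in discrete spaces, and by Journel and Monmarch\'e \cite{JM} for a gradient diffusion in a metastable domain at low temperature. Whether such a rate exists at every temperature is left open in \cite{JM}. Exact spectra are available for special finite models \cite{CT2}, \cite{Co}, and strongly mixing particle filters in discrete time are known to forget their initial state in $O(\log N)$ steps \cite{KLSV}. For Brownian particles we are not aware of any earlier proof that $\gamma_N$ stays bounded away from zero.

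Our \textit{first} main result, Theorem \ref{t:gap}, is the expansion
\begin{equation}\label{e:intro1}
\gamma_N=\lambda_1-\lambda_0-\frac{c_*}{N}+o\Bigl(\frac1N\Bigr)
\end{equation}
with an explicit constant $c_*$. It holds in every bounded smooth domain and for every smooth gradient drift. For Brownian motion in the unit interval it reads $\gamma_N=\frac{3\pi^2}{2}-\frac{32}{15N}+o(\frac1N)$.

Our \textit{second} main result, Theorem \ref{t:cutoff}, says when equilibrium is reached. The worst-case total variation distance between the law of the empirical measure and its stationary law falls from near one to near zero within a bounded window around
\begin{equation}\label{e:intro2}
t_N=\frac{\log N}{2(\lambda_1-\lambda_0)}.
\end{equation}
The same theorem extends the total variation bound of \cite{JM} to all temperatures, for large $N$ and $C^{2,\alpha}$ domains, with the asymptotically optimal rate.

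The leading term in \eqref{e:intro1} has a simple explanation. Near equilibrium a single particle is almost a diffusion with jump distribution $\rho$, so it forgets its starting point at rate $\lambda_1$. Meanwhile its position is copied by other particles at rate $\lambda_0$. (In finite spaces the same one-particle process describes the stationary fluctuations, see \cite{LPR}.) To make a proof out of this, we must show that the influences of the copies on an \textit{arbitrary} observable add up linearly. We deduce this from the fact that a bounded martingale cannot have large increments at many of the jumps.

Section 2 contains estimates on the empirical measure. In Section 3 we prove the linearization just described. Section 4 isolates the slowest modes of the semigroup and proves \eqref{e:intro1}, and Section 5 treats the cutoff. Section 6 states a question that remains open.

\subsection{Notation}
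Let $D\subset\mathbb{R}^d$, $d\ge1$, be bounded, open and connected, with $C^{2,\alpha}$ boundary. Let $U\in C^\infty(\mathbb{R}^d)$ and
\[
L=\tfrac12\Delta-\nabla U\cdot\nabla,\qquad \av{f}=\int_D f\,e^{-2U}\,dz .
\]
We write $P_t$ for the semigroup of the $L$-diffusion killed at $\partial D$, and $\ph_k$ for real Dirichlet eigenfunctions with $L\ph_k=-\lambda_k\ph_k$ and $\av{\ph_k\ph_l}=\delta_{kl}$. Put $\ph=\ph_0>0$ and $\gamma=\lambda_1-\lambda_0$, and let $r$ be the multiplicity of $\lambda_1$. The quasi-stationary distribution $\rho(f)=\av{\ph f}/\av{\ph}$ satisfies $\rho P_t=e^{-\lambda_0t}\rho$.

We use the following classical facts. The $\ph_k$ belong to $C^2(\overline D)$ and $\nabla\ph\neq0$ on $\partial D$ \cite{GT}. Hence $\ph$ is comparable to the distance from $\partial D$, and each $\ph_k/\ph$ is bounded. For bounded $f$ and $t>0$ the function $P_tf$ vanishes continuously at $\partial D$, and with $q=(d+1)/2$
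\begin{equation}\label{e:heat}
\|\nabla P_tf\|_\infty\le \frac{C\|f\|_\infty}{\sqrt{1\wedge t}},\qquad P_t(z,\cdot)\le \frac{C\rho}{(1\wedge t)^{q}},\qquad c\,\ph(z)\rho\le P_1(z,\cdot)\le C\ph(z)\rho .
\end{equation}
For the first bound see \cite[Chapter 3]{Lu}. The second follows from it and the bound $C(1\wedge t)^{-d/2}$ on the symmetric heat kernel. The third is intrinsic ultracontractivity \cite{DS}.

The particle system $X=(X^1,\dots,X^N)$ is built from independent \textit{inputs}, one for each label $i$. An input consists of a Brownian motion, which drives the $L$-diffusion of $X^i$, and a sequence of independent \textit{targets}, uniform on $\{1,\dots,N\}\setminus\{i\}$. At its $n$-th visit to $\partial D$, the particle $X^i$ jumps to the position of its $n$-th target. Almost surely no two particles hit $\partial D$ together, and the jumps do not accumulate (\cite[Theorem 2.1]{V1}, see also \cite{BBF}). Let $\tau_n$ be the time of the $n$-th jump of the system, $j_n$ the label that jumps, and $J_t$ the number of jumps up to time $t$. We set
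\[
m_x=\frac1N\sum_{i=1}^N\delta_{x_i},\qquad m_t=m_{X_t},\qquad m_t^{(i)}=\frac1{N-1}\sum_{l\ne i}\delta_{X^l_t},\qquad \theta=\frac{N}{N-1},\qquad A_t=\theta^{J_t}.
\]
The configuration $x$ with $x_i$ replaced by $z$ is denoted by $x^{i\to z}$.

Let $\cP_tF(x)=\E_x[F(X_t)]$ for bounded Borel functions $F$ on $D^N$, and let $\pi_N$ be the invariant law. (For large $N$ its existence and uniqueness also follow from Section 4.) With $\|\nu-\nu'\|_{TV}=\sup_S|\nu(S)-\nu'(S)|$ we define, as in \cite{KW},
\[
\sd_N(t)=\sup_{x\in D^N}\|\PP_x(X_t\in\cdot)-\pi_N\|_{TV},\qquad \gamma_N=-\lim_{t\to\infty}\frac1t\log\sd_N(t).
\]
The same quantities for the law of $m_t$, that is, for unlabelled particles, are called $\sd^s_N(t)$ and $\gamma^s_N$. Up to a factor $2$, $\sd_N(t)$ is the operator norm of $\cP_t$ for the seminorm $\osc F=\sup F-\inf F$. Thus $e^{-\gamma_N}$ is the spectral radius of $\cP_1$ on bounded functions modulo constants, and $e^{-\gamma_N^s}$ is its spectral radius on symmetric functions modulo constants.

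Throughout, $N$ is large and $c,C$ are positive constants that do not depend on $N$. An event holds \textit{with overwhelming probability} (w.o.p.) if, for every $p$, its complement has probability at most $C_pN^{-p}$, uniformly in the parameters. We may intersect polynomially many such events, and ignore their complements in expectations of polynomially bounded variables. Finally, $|\nu|_{BL}$ is the supremum of $|\nu(f)|$ over $1$-Lipschitz functions with $|f|\le1$.

\section{The Empirical Measure on Logarithmic Time Scales}
For a probability measure $\nu$ on $D$ let $\nu_t=\nu P_t/\nu P_t1$. Let $\cM$ be the set of probability measures $\mu$ with $a\rho\le\mu\le Ka\rho$ for some $a>0$. By \eqref{e:heat} we can fix $K$ so large that $\nu_1\in\cM$ for every $\nu$. The set $\cM$ is invariant under $\mu\mapsto\mu_t$, and its elements satisfy
\begin{equation}\label{e:M}
K^{-1}\rho\le\mu\le K\rho,\qquad K^{-1}\le e^{\lambda_0t}\mu P_t1\le K,\qquad \mu P_t1\ge e^{-K\lambda_0t}.
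\end{equation}
The last bound follows by iterating $\mu(1-P_h1)\le K\lambda_0h$ and letting $h\to0$. Moreover, for $\mu\in\cM$ and any probability measure $\nu$,
\begin{equation}\label{e:stab}
|\nu-\mu|_{BL}\le\zeta\le1\quad\Longrightarrow\quad |\nu P_t-\mu P_t|_{BL}\le C\sqrt\zeta\quad\text{for all }t\ge0.
\end{equation}
For $t\ge\zeta$ this is the gradient bound in \eqref{e:heat}. For $t<\zeta$ we have $|\nu P_t-\nu|_{BL}\le C\sqrt\zeta+\nu(1-P_\zeta1)\le C\sqrt\zeta$ by the case $t=\zeta$, and likewise for $\mu$.

\begin{lemma}\label{l:enter}
There is $c_0>0$ such that $m_1(\ph)\ge c_0$ w.o.p., uniformly in the starting point $x\in D^N$.
\end{lemma}
\begin{proof}
Since $\nabla\ph\ne0$ on $\partial D$, we have $L\ph^2=|\nabla\ph|^2-2\lambda_0\ph^2\ge c-C\ph^2$. Jumps only increase $m_t(\ph^2)$. It\^o's formula therefore gives $e^Cm_1(\ph^2)\ge c+Z_1$, where $Z$ is a continuous martingale with $Z_0=0$ and quadratic variation $O(1/N)$. Hence $Z_1\ge-c/2$ w.o.p., and it remains to use $\ph^2\le C\ph$.
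\end{proof}

The martingale in the next proof is taken from \cite{V2} and \cite{CDGR}, where second moments are estimated.

\begin{lemma}\label{l:mom}
For $p\ge2$, $x\in D^N$, $t\ge0$ and $|f|\le1$ we have
$\|A_t^{-1}m_t(f)-m_xP_tf\|_{L^p(\PP_x)}\le C_pN^{-1/2}$.
\end{lemma}
\begin{proof}
The inequality is stable under bounded pointwise limits, so let $f$ be continuous. Put $f_s=P_{t-s}f$. If $g$ vanishes on $\partial D$, a jump multiplies $m_s(g)$ by $\theta$ on average. Hence $A_s^{-1}m_s(f_s)$ is a bounded martingale, and
\[
A_s^{-1}m_s(f_s^2)-V_s,\qquad V_s=\int_0^sA_u^{-1}m_u(|\nabla f_u|^2)\,du,
\]
is a local martingale. The second fact gives $\E[V_t-V_\sigma\mid\mathcal F_\sigma]\le1$ for all stopping times $\sigma\le t$, so $\E V_t^k\le k!$ by the energy inequality \cite[Chapter VI]{DM}. The continuous part of the first martingale has quadratic variation at most $V_t/N$. Its squared jumps sum to at most $4N^{-2}\sum_{n\ge0}\theta^{-2n}\le4/N$. The Burkholder--Davis--Gundy inequality completes the proof.
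\end{proof}

We call a pair $(x,\mu)$ \textit{$\beta$-regular} if $\mu\in\cM$ and $|m_x-\mu|_{BL}\le N^{-\beta}$. Decrease $c_0$ so that $2c_0\le\rho(\ph)/K$, put $\kappa=1/(9d+9)$, and define
\[
B=\{x: m_x(\ph)\ge c_0\},\qquad G=\{x:(x,\mu)\text{ is $\kappa$-regular for some }\mu\}\subset B .
\]
A statement about $\beta$-regular pairs that involves $\eps$ and $b$ means that for each $\beta>0$ there are $\eps,b\in(0,1)$, depending only on $\beta,D,U$, for which it holds uniformly when $N$ is large. Such statements remain true if $\eps$ and $b$ are decreased, and we decrease them freely. In particular, for $t\le\eps\log N$ we can absorb factors $Ce^{Ct}$ and $\log N$ into $N^{-b}$.

\begin{lemma}\label{l:lln}
\textup{(a)} There is $\eps>0$ such that for $x\in B$ and $t\le\eps\log N$ the following hold w.o.p.: $A_t\le Ce^{\lambda_0t}$ and, if $t\ge1$, the pair $(X_t,(m_x)_t)$ is $2\kappa$-regular.

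\textup{(b)} If $(x,\mu)$ is $\beta$-regular, then w.o.p.\ the following event occurs:
\[
\cE=\bigl\{|m_t-\mu_t|_{BL}+|A_t\,\mu P_t1-1|\le N^{-b}\text{ for all }t\le\eps\log N\bigr\}.
\]
\end{lemma}
\begin{proof}
Divide $D$ into $O(N^{3\kappa d})$ cells of diameter at most $N^{-3\kappa}$. By Lemma \ref{l:mom}, the masses given to each cell by $A_t^{-1}m_t$ and $m_xP_t$ differ w.o.p.\ by at most $N^{-1/3}$. So for each $t$, w.o.p.
\[
|A_t^{-1}m_t-m_xP_t|_{BL}\le CN^{-3\kappa}.
\]
Since $m_xP_t1\ge c\,m_xP_t\ph\ge ce^{-\lambda_0t}$ on $B$, normalization gives (a).

For (b) put $\zeta=N^{-3\kappa}+N^{-\beta/2}$. By \eqref{e:stab}, w.o.p.\ $|A_s^{-1}m_s-\mu P_s|_{BL}\le C\zeta$ for all multiples $s\le N$ of $1/N$. Let $s\le t\le s+1/N$. Monotonicity of $A$ and \eqref{e:M} give
\[
A_t^{-1}(J_t-J_s)/N\le A_s^{-1}-A_t^{-1}\le A_s^{-1}-A_{s+1/N}^{-1}\le C\zeta .
\]
W.o.p.\ all particles that do not jump in $(s,t]$ move by at most $N^{-1/3}$, simultaneously for all such $s,t$. Also $|\mu P_t-\mu P_s|_{BL}\le CN^{-1/2}$. Hence $|A_t^{-1}m_t-\mu P_t|_{BL}\le C\zeta$ for all $t\le\log N$, and we normalize again.
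\end{proof}

On $\cE$ we obtain from \eqref{e:M} that
\begin{equation}\label{e:count}
A_t\le2Ke^{\lambda_0t},\qquad J_t-J_s\le N\log(A_t/A_s)\le CN(t-s+N^{-b})\qquad(s\le t\le\eps\log N).
\end{equation}
Moreover, on $\cE$ every configuration that differs from $X_t$ in at most two coordinates lies in $B$ and forms a $b/2$-regular pair with $\mu_t$.

The dependence of $F$ on the $i$-th particle is described by the function $\sD_iF(x)$ on $D$ given by
\[
\sD_iF(x)(z)=F(x^{i\to z})-F(x).
\]
For $S\subset D^N$ we put
\[
\|F\|_S=\sup_{x\in S}\max_i\,\osc\sD_iF(x)+N^{-2}\osc F,\qquad \|F\|=\|F\|_G .
\]
Since $N^{-2}\osc F\le\|F\|_S\le2\osc F$, spectral radii may be computed in the norm $\|\cdot\|$. For a first estimate we follow the set of particles that are affected by a given one, as in \cite{FM}.

\begin{lemma}\label{l:crude}
There is $\eps>0$ such that for $t\le\eps\log N$
\[
\text{\textup{(a)} }\|\cP_tF\|_B\le Ce^{\lambda_0t}\|F\|_{D^N},\quad
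\text{\textup{(b)} }\|\cP_tF\|_B\le Ce^{\lambda_0t}\|F\|\text{ if }t\ge1,\quad
\text{\textup{(c)} }\osc\cP_2F\le CN\|F\|.
\]
\end{lemma}
\begin{proof}
Run $X$ from $x\in B$ and $X'$ from $x^{i\to z}$ with the same inputs. Let $I_0=\{i\}$, and add a label to $I$ when it jumps in $X$ to a target in $I$. By induction over the jumps, $X_t$ and $X_t'$ agree outside $I_t$. Each jump increases $|I|$ with conditional probability at most $|I|/(N-1)$. Therefore $A_t^{-k}|I_t|(|I_t|+1)\cdots(|I_t|+k-1)$ is a supermartingale, and $\E(|I_t|/A_t)^k\le k!$. By Lemma \ref{l:lln}(a) we get $\E|I_t|\le Ce^{\lambda_0t}$ and, for small $\eps$, $|I_t|\le\sqrt N$ w.o.p.

Now change the coordinates in $I_t$ one at a time to pass from $X_t$ to $X'_t$. This proves (a). If $t\ge1$, all intermediate configurations lie in $G$ w.o.p.\ by Lemma \ref{l:lln}(a), which proves (b).

Any two points of $B$ are joined within $B$ by at most $N$ changes of one coordinate: first make those changes that increase $\ph$. By (b), the oscillation of $\cP_1F$ over $B$ is thus at most $CN\|F\|$. Lemma \ref{l:enter} now gives (c).
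\end{proof}

\section{The Influence of a Single Particle}
In this section $(x,\mu)$ is $\beta$-regular, $t\le\eps\log N$ and $i$ is a fixed label. We write
\[
u_s=\cP_sF,\qquad [F]_t=\sup_{0\le s\le t}\|u_s\|_B,
\]
and assume $[F]_t\le1$ until the statement of Proposition \ref{p:lin}. After subtracting a constant we have $|F|\le N^2$. In identities between functions on $D$, the symbol $O(\cdot)$ bounds the \textit{oscillation} of the error, so that additive constants are ignored. The symbol $\sum_{(s,j)}$ denotes the sum over all $(s,j)=(\tau_n,j_n)$ with $\tau_n\le t$ and $n\le N\log N$. The last restriction is void on $\cE$ for small $\eps$. It makes all sums polynomially bounded, so that the complement of $\cE$ can be ignored.

\subsection{A passive particle}
Consider the $L$-diffusion whose jump distribution at time $s$ is $\mu_s$. Its transition operator from time $0$ to time $t$ is
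\begin{equation}\label{e:Q}
Q^\mu_tg=P_tg+(1-P_t1)\mu_t(g)=P_t\bigl(g-\mu_t(g)\bigr)+\mu_t(g).
\end{equation}
We take \eqref{e:Q} as the definition. It shows that $Q^\mu_t$ is a Markov kernel, that $Q^\mu_sQ^{\mu_s}_{t-s}=Q^\mu_t$, and that $Q^\mu_t$ satisfies the first two bounds in \eqref{e:heat}.

Let $Y$ be an additional particle with its own input, started at $z$, whose jump distribution at time $s$ is $m_s^{(i)}$. It has no effect on $X$. The next lemma is a quantitative, time-dependent counterpart of the continuity in the jump distribution proved in \cite[Section 4]{KW}.

\begin{lemma}\label{l:passive}
The jumps of $Y$ do not accumulate. On $\cE$ we have, for all $z\in D$ and $0<t\le\eps\log N$,
\[
\|\PP(Y_t\in\cdot\mid X)-Q^\mu_t(z,\cdot)\|_{TV}\le N^{-b}(1\wedge t)^{-q}.
\]
\end{lemma}
\begin{proof}
Fix the path of $X$ and let $k$ be the mean measure of the jump times of $Y$. Apply It\^o's formula to $\ph(Y)$ up to the $n$-th jump and let $n\to\infty$. This gives
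\begin{equation}\label{e:ito}
k([0,t])\,\inf_{s\le t}m_s^{(i)}(\ph)\le(1+\lambda_0t)\|\ph\|_\infty .
\end{equation}
The infimum is positive, since no two particles of $X$ reach $\partial D$ together. On $\cE$ it is at least $c_0$, and $|m^{(i)}_s-\mu_s|_{BL}\le\zeta:=2N^{-b}$. It suffices to bound the total variation distance by $C(1+t)\sqrt\zeta\,(1\wedge t)^{-q}$, and we may assume $t\ge2\zeta$.

Decomposing at the last jump before $t-\zeta$, we see that $Y$ jumps in $(t-\zeta,t]$ with probability
\[
p=P_{t-\zeta}(1-P_\zeta1)(z)+\int_{[0,t-\zeta]}m_s^{(i)}\bigl(P_{t-\zeta-s}1-P_{t-s}1\bigr)\,k(ds).
\]
The first term is at most $C\zeta(1\wedge t)^{-q}$ by \eqref{e:heat}. The integrand is at most $C\sqrt\zeta$ by \eqref{e:M} and \eqref{e:stab}. Now let $|g|\le1$ and $\mu_t(g)=0$, so that $Q^\mu_tg=P_tg$ and $\mu_sP_{t-s}g=0$. Decomposing at the last jump before $t$ and using \eqref{e:stab} again, we get
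\[
\bigl|\E[g(Y_t)\mid X]-P_tg(z)\bigr|\le p+\int_{[0,t-\zeta]}|m_s^{(i)}P_{t-s}g|\,k(ds)\le p+C(1+t)\sqrt\zeta.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:duhamel}
Uniformly in $z\in D$, up to an error of absolute value at most $1/N$,
\begin{equation}\label{e:duhamel}
u_t(x^{i\to z})=\E_xF(X_t^{i\to Y_t})+\frac1{N-1}\E_x\sum_{(s,j),\,j\ne i}\Bigl(u_{t-s}(X_s^{i\to Y_s,\,j\to Y_s})-u_{t-s}(X_s^{i\to Y_s,\,j\to X^i_s})\Bigr).
\end{equation}
If $\delta=N^{-\eta}$ with $\eta>0$ sufficiently small in terms of $\beta$, and if $\delta\le t\le2\delta$, then
\begin{equation}\label{e:short}
\sD_iu_t(x)=Q^\mu_t\,\E_x\bigl[\mathbf 1_B(X_t)\,\sD_iF(X_t)\bigr]+O(\delta).
\end{equation}
\end{lemma}
\begin{proof}
The process $\tilde X_s=X_s^{i\to Y_s}$ starts at $x^{i\to z}$. Between the jump times of $(X,Y)$ it consists of $N$ independent $L$-diffusions in $D$. At these times it obeys the Fleming--Viot rule, with one exception: a particle $j\ne i$ jumps with probability $1/(N-1)$ to $X_s^i$, where the rule would send it to $Y_s$. By the strong Markov property, the expected decrease of $u_{t-s}(\tilde X_s)$ from one jump time of $(X,Y)$ to the next is therefore the corresponding term of the sum in \eqref{e:duhamel}, including its factor $1/(N-1)$. We add these identities up to the time $t\wedge\tau_{\lfloor N\log N\rfloor}$, which equals $t$ on $\cE$. This proves \eqref{e:duhamel}.

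If $t\le2\delta$, then on $\cE$ the sum has $O(N\delta)$ terms by \eqref{e:count}, each bounded by $1$. In the first term of \eqref{e:duhamel} we use Lemma \ref{l:passive}, with $\eta$ so small that $N^{-b}\delta^{-q}\le\delta$. This proves \eqref{e:short}.
\end{proof}

\subsection{Second differences}
In \eqref{e:duhamel} the position $Y_s$ enters through two coordinates. We will show that their effects separate. The reason is that a bounded observable is insensitive to the landing points of most jumps.

\begin{lemma}\label{l:invisible}
If $|H|\le1$, then $\E_x\sum_{(s,j)}\osc\sD_j\cP_{t-s}H(X_s)\le N^{1-b}$.
\end{lemma}
\begin{proof}
For a jump $(s,j)$ let $f(w)=\cP_{t-s}H(X_s^{j\to w})$ and $\nu=m_s^{(j)}$. Both are known just before the target is drawn. Drawing the target changes the conditional expectation of $H(X_t)$ from $\nu(f)$ to $f(X^j_s)$, and $X_s^j$ has conditional law $\nu$. Martingale increments are orthogonal, so
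\begin{equation}\label{e:bessel}
\E_x\sum_{(s,j)}\Var_\nu f\le1 .
\end{equation}
It remains to bound $\osc f$ in terms of this variance. Let $\delta=N^{-\eta}$ with $\eta$ small, and suppose that $\cE$ occurs and $s\le t-\delta$. Apply \eqref{e:short} to the pair $(X_s,\mu_s)$, the label $j$ and the function $\cP_{t-s-\delta}H/4$. It shows that $f$ is within $O(\delta)$ of a function with Lipschitz constant $C\delta^{-1/2}$. Hence $f$ varies by at most $C\delta$ on each ball of radius $\delta^{3/2}$ centred in $D$. Testing with a tent function on such a ball, and using $\mu_s\ge\rho/K$, we find that its $\nu$-measure is at least $c\delta^{3q}-CN^{-b}\delta^{-3/2}\ge c\delta^{3q}/2$. Consequently
\[
\osc f\le C\delta+C\delta^{-3q/2}(\Var_\nu f)^{1/2}.
\]
On $\cE$ there are $O(N\delta)$ jumps after $t-\delta$. By \eqref{e:bessel} and the Cauchy--Schwarz inequality, the expectation in the lemma is at most $C\delta N\log N+C\delta^{-3q/2}(N\log N)^{1/2}$. For small $\eta$ this has the required form.
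\end{proof}

For $j\ne i$ let $\omega_{ij}F(y)=\sup_{w,w'\in D}\osc\bigl(\sD_iF(y^{j\to w})-\sD_iF(y^{j\to w'})\bigr)$. This is the largest second difference of $F$ in the coordinates $i$ and $j$.

\begin{lemma}\label{l:second}
We have $\E_x\sum_{(s,j),\,j\ne i}\omega_{ij}u_{t-s}(X_s)\le N^{1-b}$.
\end{lemma}
\begin{proof}
Let $\delta=N^{-\eta}$, where $\eta$ is now also small compared with the exponent in Lemma \ref{l:invisible}. On $\cE$ each term is at most $2$, so the jumps after $t-2\delta$ contribute $O(N\delta)$. For a multiple $s'\le t$ of $\delta$ and for $v\in D$ put
\[
H_{s',v}(y)=\mathbf 1_B(y)\,\sD_iu_{t-s'}(y)(v),\qquad\text{so that }|H_{s',v}|\le1 .
\]
Given a jump $(s,j)$ with $s\le t-2\delta$, let $s'$ be the multiple of $\delta$ in $[s+\delta,s+2\delta)$. On $\cE$ we may apply \eqref{e:short} to each pair $(X_s^{j\to w},\mu_s)$. This gives
\[
\sD_iu_{t-s}(X_s^{j\to w})=\int_D Q^{\mu_s}_{s'-s}(\,\cdot\,,dv)\;\cP_{s'-s}H_{s',v}(X_s^{j\to w})+O(\delta).
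\]
The kernel does not depend on $w$ and is bounded by $C\delta^{-q}\rho$. Therefore
\[
\omega_{ij}u_{t-s}(X_s)\le C\delta+C\delta^{-q}\int_D\osc\sD_j\cP_{s'-s}H_{s',v}(X_s)\,\rho(dv).
\]
We apply Lemma \ref{l:invisible}, with time horizon $s'$, for each $v$ and each of the at most $t/\delta$ values of $s'$. The total is at most $C(\delta N+\delta^{-q-1}N^{1-b})\log N$, which has the required form.
\end{proof}

\subsection{Linearization}
Let
\[
a_t^j=\sum_{n\le J_t,\ j_n=j}(\theta^n-\theta^{n-1})
\]
be the part of the growth of $A$ that is due to jumps of particle $j$. Thus $\sum_ja^j_t=A_t-1$. The following formula is our main tool. It requires neither continuity nor symmetry of $F$.

\begin{proposition}\label{p:lin}
Let $(x,\mu)$ be $\beta$-regular and $1\le t\le\eps\log N$. For every bounded $F$ and every $i$,
\[
\sD_i\cP_tF(x)=Q_t^\mu\,\E_x\Bigl[\sD_iF(X_t)+\sum_{j=1}^Na_t^j\,\sD_jF(X_t);\ A_t\le2Ke^{\lambda_0t}\Bigr]+O\bigl(N^{-b}[F]_t\bigr).
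\]
\end{proposition}
\begin{proof}
Let $[F]_t\le1$. We first show that for $N^{-b}\le t\le\eps\log N$
\begin{equation}\label{e:volterra}
\sD_iu_t(x)=Q^\mu_t\,\E_x\sD_iF(X_t)+(\theta-1)\,\E_x\sum_{(s,j)}Q^\mu_s\,\sD_ju_{t-s}(X_s)+O(N^{-b}).
\end{equation}
The summand in \eqref{e:duhamel} differs from
\[
\sD_ju_{t-s}(X_s)(Y_s)-\sD_ju_{t-s}(X_s)(X_s^i)
\]
by at most $\omega_{ij}u_{t-s}(X_s)$, and Lemma \ref{l:second} controls these errors. The second term does not depend on $z$ and can be dropped. Now integrate out $Y$ given $X$, and let $\delta=N^{-\eta}$ with $\eta$ small. For $s\ge\delta$, Lemma \ref{l:passive} replaces the conditional law of $Y_s$ by $Q^\mu_s(z,\cdot)$ at a cost $O(\delta)$ per term. The same applies to $Y_t$ if $t\ge\delta$. On $\cE$ there are only $O(N\delta)$ jumps before $\delta$. Finally we add the terms with $j=i$. Their expected number on $\cE$ is $O(1+t)$, by the argument for \eqref{e:ito} applied to $X^i$ until $X$ leaves $B$. After decreasing $b$ we obtain \eqref{e:volterra}.

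To solve \eqref{e:volterra}, let $\bar n$ be the largest integer with $\theta^{\bar n}\le2Ke^{\lambda_0t}$. On $\cE$ we have $J_t\le\bar n\le N\log N$. For $1\le n\le\bar n$ put
\[
g_n=\E_x\bigl[Q^\mu_{\tau_n}\sD_{j_n}u_{t-\tau_n}(X_{\tau_n});\,\tau_n\le t\bigr],\qquad
h_n=Q^\mu_t\,\E_x\bigl[\sD_{j_n}F(X_t);\,\tau_n\le t\bigr].
\]
By Lemma \ref{l:lln}(b) there is $\beta'>0$ such that w.o.p.\ the pair $(X_{\tau_n},\mu_{\tau_n})$ is $\beta'$-regular whenever $\tau_n\le t$. On the $\mathcal F_{\tau_n}$-measurable event that it is $\beta'$-regular and $\tau_n\le t-N^{-b}$, we apply \eqref{e:volterra} to this pair, with the label $j_n$ and the horizon $t-\tau_n$. We then apply $Q^\mu_{\tau_n}$, which does not increase oscillations. The strong Markov property yields
\[
g_n=h_n+(\theta-1)\sum_{n<l\le\bar n}g_l+e_n,\qquad \osc e_n\le CN^{-b}+C\,\PP_x(t-N^{-b}<\tau_n\le t).
\]
Here we used that, on $\cE\cap\{t-N^{-b}<\tau_n\le t\}$, the integrands of $g_n$, of $h_n$ and of $(\theta-1)\sum_{l>n}g_l$ are bounded. By \eqref{e:count}, $\sum_n\osc e_n\le CN^{1-b}\log N$. The tail sums $S_n=\sum_{l=n}^{\bar n}g_l$ satisfy $S_n=\theta S_{n+1}+h_n+e_n$. Hence
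\[
(\theta-1)S_1=\sum_{n=1}^{\bar n}(\theta^n-\theta^{n-1})h_n+O\bigl(e^{\lambda_0t}N^{-b}\log N\bigr).
\]
We insert this into \eqref{e:volterra} and decrease $\eps$ and $b$.
\end{proof}

A first consequence is that a symmetric observable depends only weakly on each particle after a bounded time.

\begin{proposition}\label{p:smooth}
There is an integer $s_0$, independent of $N$, such that $\|\cP_{s_0}F\|\le CN^{-1/2}\|F\|_\infty$ for every symmetric $F$.
\end{proposition}
\begin{proof}
Let $(x,\mu)$ be $\kappa$-regular. Call a label \textit{idle} if during $[0,1]$ it neither jumps nor is the target of a jump. We claim that w.o.p.\ there are at least $cN$ idle labels. Whether a label jumps before time $1$ depends only on its own Brownian motion, and $m_xP_11\ge c$. By Hoeffding's inequality, w.o.p.\ at least $cN$ labels do not jump. Condition on all Brownian motions, and let $Z_n$ count those among these labels that are not targets of the first $n$ jumps. Then $(1-\frac1{N-1})^{-n}Z_n$, stopped at $n=J_1$, is a martingale, with bounded increments for $n\le CN$. Since $J_1\le CN$ w.o.p., Azuma's inequality proves the claim.

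A given set $S$ is the set of idle labels if and only if each diffusion $l\in S$ survives up to time $1$ and a further event occurs which depends only on the inputs of the labels outside $S$. Condition on the idle set and on those inputs. This determines $A_1$, all $a_1^j$ and all non-idle particles. The positions $X^l_1$ of the idle particles are then independent, with laws $(\delta_{x_l})_1\ge\rho/K$. We may thus generate each of them by tossing a coin and, with probability $1/K$, sampling from $\rho$. Call these labels \textit{fresh}, and let $\mathcal G$ be generated by the above conditioning, the coins, and the positions that are not fresh. W.o.p.\ there are at least $cN$ fresh labels, and given $\mathcal G$ their positions are independent with law $\rho$.

Let $H$ be symmetric with $|H|\le1$, and let $f$ be bounded with $\rho(f)=0$. Fix $j$, let $W_1,\dots,W_k$ be the positions of the fresh labels other than $j$, and let $W_0$ be an independent sample from $\rho$. Since $H(X_1^{j\to W_0})$ is symmetric in $W_0,\dots,W_k$,
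\begin{equation}\label{e:fresh}
\bigl|\E_x\bigl[\rho\bigl(f\,\sD_jH(X_1)\bigr)\mid\mathcal G\bigr]\bigr|
=\Bigl|\E_x\Bigl[H(X_1^{j\to W_0})\frac1{k+1}\sum_{l=0}^kf(W_l)\Bigm|\mathcal G\Bigr]\Bigr|\le\frac{\|f\|_\infty}{\sqrt{k+1}} .
\end{equation}
Now let $|F|\le1$ be symmetric. Apply Proposition \ref{p:lin} with $t=1$ to $H=\cP_{n+1}F$, for which $[H]_1\le C\|\cP_nF\|$ by Lemma \ref{l:crude}(b). We have $Q_1^\mu(z,\cdot)-Q^\mu_1(z',\cdot)=f\rho$ with $|f|\le C$ and $\rho(f)=0$. The weights in the proposition are $\mathcal G$-measurable and have bounded sum. So \eqref{e:fresh} gives
\[
\|\cP_{n+2}F\|\le CN^{-1/2}+CN^{-b}\|\cP_nF\| .
\]
We iterate this $\lceil1/(2b)\rceil$ times, starting from $\|F\|\le4$.
\end{proof}

\section{Asymptotics of the Spectral Gap}
Since the process is not reversible, approximate eigenfunctions alone do not locate its spectrum. We first construct such functions, and then show that after a time of order $\log N$ the rescaled semigroup is close in norm to a projection onto their span.

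\subsection{Approximate eigenfunctions}
For $1\le k\le r$ and $m=m_x$ define
\begin{gather*}
\chi_k(x)=\rho(\ph)\Bigl(\frac{m(\ph_k)m(\ph^2)}{m(\ph)^3}-\frac{m(\ph_k\ph)}{m(\ph)^2}\Bigr),\qquad
\Psi_k(x)=N\rho(\ph)\frac{m(\ph_k)}{m(\ph)}+\chi_k(x),\\
\Theta_k(x)=\rho(\ph)\Bigl(\frac{m(\ph_k)m(|\nabla\ph|^2)}{m(\ph)^3}-\frac{m(\nabla\ph_k\cdot\nabla\ph)}{m(\ph)^2}\Bigr).
\end{gather*}
Outside $B$ we replace $m(\ph)$ in the denominators by $c_0$. Then $|\Psi_k|\le CN$ and $\|\Theta_k\|_{D^N}\le C/N$. For $\mu\in\cM$ and a bounded function $h$ on $D$ put
\[
\psi^\mu_k=\frac{\rho(\ph)}{\mu(\ph)}\Bigl(\ph_k-\frac{\mu(\ph_k)}{\mu(\ph)}\ph\Bigr),\qquad \ell_k(h)=\av{\ph_k\,(h-\rho(h))}.
\]
Without the index $k$, these symbols denote vectors with $r$ components. Note that $\ell$ vanishes on constants, $\psi_k^\rho=\ph_k$ and $\ell_k(\ph_l)=\delta_{kl}$. Taylor's formula gives
\begin{equation}\label{e:gradPsi}
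\sD_i\Psi_k(x)=\psi^\mu_k+O(N^{-\kappa})\qquad\text{for $\kappa$-regular }(x,\mu).
\end{equation}
The functions $1,\ph_1,\dots,\ph_r$ are linearly independent, and there are $\kappa$-regular pairs with $\mu=\rho$. Hence $c|v|\le\|v\cdot\Psi\|\le C|v|$ for $v\in\mathbb{R}^r$. From now on we write $\Lambda_t=e^{\gamma t}\cP_t$.

\begin{lemma}\label{l:eigen}
For $0\le t\le1$ and $1\le k\le r$,
\[
\Lambda_t\Psi_k=\Psi_k+2\int_0^t\Lambda_s\Theta_k\,ds+E_{k,t},
\]
where $E_{k,t}$ is symmetric, $\|E_{k,t}\|\le C/N$ and $\|\cP_2E_{k,t}\|_\infty\le C/N$.
\end{lemma}
\begin{proof}
We compute in the interior of $B$. Between jumps, a smooth function $\Xi(m(f_1),\dots,m(f_p))$ has drift
\[
\sum_a\partial_a\Xi\;m(Lf_a)+\frac1{2N}\sum_{a,a'}\partial_a\partial_{a'}\Xi\;m(\nabla f_a\cdot\nabla f_{a'}).
\]
So the drift of $\Psi_k-\chi_k$ is exactly $-\gamma(\Psi_k-\chi_k)+\Theta_k$. From $L\ph^2=|\nabla\ph|^2-2\lambda_0\ph^2$ and $L(\ph_k\ph)=\nabla\ph_k\cdot\nabla\ph-(\lambda_0+\lambda_1)\ph_k\ph$ we find that the drift of $\chi_k$ is $-\gamma\chi_k+\Theta_k+O(1/N)$.

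All test functions occurring in $\Psi_k$ vanish on $\partial D$. Just before a jump, let $m$ be the empirical measure restricted to $D$. The jump adds $\delta_y/N$ to $m$, where $y$ has law $\theta m$. We expand to second order. The function $\Psi_k-\chi_k$ is homogeneous of degree $0$ in $m$, so by Euler's identity its first-order term has mean zero. Its mean increment is therefore
\[
\frac{\rho(\ph)}{N}\int_D\Bigl(\frac{m(\ph_k)\ph(y)^2}{m(\ph)^3}-\frac{\ph_k(y)\ph(y)}{m(\ph)^2}\Bigr)\theta\,m(dy)+O(N^{-2})=\frac{\chi_k}{N-1}+O(N^{-2}).
\]
The function $\chi_k$ is homogeneous of degree $-1$, so its mean increment is $-\chi_k/(N-1)+O(N^{-2})$. Thus the mean increment of $\Psi_k$ at a jump is $O(N^{-2})$.

Let $(x,\mu)$ be $\kappa/2$-regular. Apply It\^o's formula to $e^{\gamma s}\Psi_k(X_s)$, stopped when $X$ leaves the interior of $B$ or has made $CN$ jumps. For large $C$, neither happens before time $1$ on $\cE$. We obtain $|E_{k,t}(x)|\le C/N$. This covers $G$ and all modifications of its points in one coordinate. Everywhere else $|E_{k,t}|\le CN$. Hence $\|E_{k,t}\|\le C/N$. The last assertion holds because $X_2\in G$ w.o.p.\ from every starting point, by Lemmas \ref{l:enter} and \ref{l:lln}(a).
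\end{proof}

\subsection{The semigroup at logarithmic times}
Let $\gamma'=\min(\gamma,\lambda_{r+1}-\lambda_1)>0$. For $t\ge1$ and $|f|\le1$, the eigenfunction expansion of $P_tf$, cut off after the index $r$, has a uniform error of at most $Ce^{-\lambda_{r+1}t}$. In particular, if $\nu(\ph)\ge c_0$, then
\begin{equation}\label{e:flow}
\|\nu_t-\rho\|_{TV}\le Ce^{-\gamma t},\qquad \nu P_t1=e^{-\lambda_0t}\frac{\nu(\ph)}{\rho(\ph)}\bigl(1+O(e^{-\gamma t})\bigr).
\end{equation}
Let $\mu\in\cM$, $\osc h\le1$ and $f=h-\mu_t(h)$. The relation $\mu P_tf=0$ eliminates the coefficient $\av{\ph f}$ from the expansion of $P_tf$. Also $\av{\ph_kf}=\ell_k(h)+O(e^{-\gamma t})$. By \eqref{e:Q} this gives
\begin{equation}\label{e:Qexp}
Q^\mu_th=(\mu P_t1)\,e^{-\gamma t}\bigl(\ell(h)\cdot\psi^\mu+O(e^{-\gamma't})\bigr).
\end{equation}

Fix $b$ as in Lemma \ref{l:lln} and Proposition \ref{p:lin} for $\beta=\kappa$. Then fix $\eps\le b/(2\lambda_1)$ so small that these results and Lemma \ref{l:crude} apply up to time $2\eps\log N$. Put
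\[
T=\lfloor\eps\log N\rfloor,\qquad a=\min(\gamma'\eps,\lambda_0\eps,b/2,\kappa),\qquad n_0=2+\lceil2/(\gamma\eps)\rceil,\qquad R=\Lambda_{n_0T}.
\]

\begin{lemma}\label{l:rank}
\textup{(a)} We have $\|\Lambda_tF\|\le C\|F\|$ for $1\le t\le n_0T$.

\textup{(b)} If $\|F\|\le1$, there is $v\in\mathbb{R}^r$ with $|v|\le C$ and $\|RF-v\cdot\Psi\|\le CN^{-a}$.

\textup{(c)} Let $v\in\mathbb{R}^r$ be fixed. If $\|F\|_{D^N}\le C$ and $|\ell(\sD_jF(y))-v|\le C(|m_y-\rho|_{BL}+1/N)$ for all $j$ and all $y\in G$, then $\|RF-v\cdot\Psi\|\le CN^{-a}$.
\end{lemma}
\begin{proof}
Call $F$ \textit{tame} if $[F]_t\le Ce^{\lambda_0t}$ for $0\le t\le T$. By Lemma \ref{l:crude}, $F$ is tame if $\|F\|_{D^N}\le C$, or if $F=\cP_1F'$ with $\|F'\|\le C$. For tame $F$ the function
\[
V^t_F(x)=\E_x\Bigl[\mathbf 1_G(X_t)\sum_j\frac{a^j_t}{A_t}\,\ell\bigl(\sD_jF(X_t)\bigr)\Bigr]
\]
is bounded by a constant. Let $(x,\mu)$ be $\kappa$-regular and $1\le t\le T$. By Lemma \ref{l:lln}, w.o.p.\ $X_t\in G$ and $A_t\,\mu P_t1=1+O(N^{-b})$. So Proposition \ref{p:lin} and \eqref{e:Qexp} give
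\begin{equation}\label{e:block}
\sD_i\Lambda_tF(x)=V_F^t(x)\cdot\psi^\mu+O\bigl(e^{-\gamma't}+e^{-\lambda_0t}+N^{-b/2}\bigr).
\end{equation}
The error $e^{-\lambda_0t}$ accounts for the term $\sD_iF(X_t)$ in the proposition.

(a) Let $\|F\|\le1$. For $1\le t\le2$ use Lemma \ref{l:crude}(b). For $2\le t\le T$ apply \eqref{e:block} to $\cP_1F$, and note that $N^{-2}\osc\Lambda_tF\le Ce^{\gamma T}/N\le C$ by Lemma \ref{l:crude}(c). A longer time is divided into at most $n_0$ pieces with lengths in $[1,T]$.

(b) Suppose first that $F$ is tame. For $1\le n\le n_0$ put $F_n=\Lambda_{nT}F$ and $V_n=\cP_{(n-1)T}V^T_F$. By (a) each $F_n$ is tame, and by (a) and Lemma \ref{l:crude}(c) we have $\osc F_n\le CN$. We claim that
\begin{equation}\label{e:induction}
\sD_iF_n(x)=V_n(x)\cdot\psi^\mu+O(N^{-a})\qquad\text{for all $i$ and all $\kappa$-regular }(x,\mu).
\end{equation}
For $n=1$ this is \eqref{e:block}. Assume it for $n$, and let $\nu=(m_x)_T$. W.o.p.\ the pair $(X_T,\nu)$ is $\kappa$-regular, and $\psi_k^\nu=\ph_k+O(N^{-a})$ by \eqref{e:flow}. Hence w.o.p.\ $\ell(\sD_jF_n(X_T))=V_n(X_T)+O(N^{-a})$ for all $j$. The weights $a_T^j/A_T$ sum to $1-A_T^{-1}$, and $\E_xA_T^{-1}=O(N^{-a})$ by Lemma \ref{l:mom}. Thus $V^T_{F_n}(x)=V_{n+1}(x)+O(N^{-a})$, and \eqref{e:block} gives the claim for $n+1$.

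For $n\in\{n_0-1,n_0\}$, part (a) and Lemma \ref{l:crude}(c) show that each component of $V_n$ has oscillation at most $CNe^{-\gamma(n-1)T}\le C/N$. So $V_n$ may be replaced in \eqref{e:induction} by any one of its values $v$. Comparison with \eqref{e:gradPsi} gives $\|F_n-v\cdot\Psi\|\le CN^{-a}$. If we only know that $\|F\|\le1$, we apply this with $n=n_0-1$ to the tame function $\Lambda_TF$.

(c) Here $F$ is tame, and $V_F^T=v+O(N^{-a})$ on $B$ by Lemma \ref{l:lln}(a) and \eqref{e:flow}. By Lemma \ref{l:enter}, $V_{n_0}=v+O(N^{-a})$ everywhere, and we conclude as in (b).
\end{proof}

\subsection{The expansion of $\gamma_N$}
We can now state and prove the first main theorem.

\begin{theorem}\label{t:gap}
Let $c_*$ be the largest real part of an eigenvalue of the $r\times r$ matrix
\[
M_{kl}=2\lambda_0\av{\ph}\bigl(\delta_{kl}\av{\ph^3}-\av{\ph\ph_k\ph_l}\bigr)-2\lambda_1\av{\ph^2\ph_k}\av{\ph_l},\qquad 1\le k,l\le r .
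\]
Then $\gamma_N=\gamma^s_N$ for all large $N$, and
\[
\gamma_N=\lambda_1-\lambda_0-\frac{c_*}N+o\Bigl(\frac1N\Bigr)\qquad\text{as }N\to\infty .
\]
\end{theorem}
\begin{proof}
We work in the Banach space of bounded Borel functions modulo constants, with the norm $\|\cdot\|$. In this proof $O(\cdot)$ refers to this norm or to the associated operator norm. Let $\cV$ be the span of $\Psi_1,\dots,\Psi_r$. By Lemmas \ref{l:eigen} and \ref{l:crude}(a),
\begin{equation}\label{e:almost}
\|\Lambda_tH-H\|\le CN^{-1}\|H\|\qquad(H\in\cV,\ 0\le t\le1).
\end{equation}

\textit{The spectral projection.} Telescoping \eqref{e:almost} with the help of Lemma \ref{l:rank}(a) gives $\|RH-H\|\le CN^{-1}\log N\,\|H\|$ on $\cV$. Together with Lemma \ref{l:rank}(b) this shows that $R^2-R=O(N^{-a})$. Using the binomial series, define
\[
\Pi=\tfrac12+(R-\tfrac12)\bigl(1+4(R^2-R)\bigr)^{-1/2}.
\]
Then $\Pi^2=\Pi$ and $\Pi=R+O(N^{-a})$. As a norm limit of polynomials in $R$, the projection $\Pi$ commutes with every $\Lambda_t$ and preserves symmetry.

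On $\cV$ the map $\Pi$ differs from the identity by $O(N^{-a})$. By Lemma \ref{l:rank}(b), every unit vector of $\Ran\Pi$ is within $O(N^{-a})$ of $\cV$, and hence of $\Pi\cV$. By Riesz's lemma, $\Ran\Pi=\Pi\cV$. This space consists of symmetric functions, and the $\Pi\Psi_k$ form a basis of it with $c|v|\le\|v\cdot\Pi\Psi\|\le C|v|$. Applying $\Pi$ to \eqref{e:almost}, we get $\Lambda_t=1+O(1/N)$ on $\Ran\Pi$ for $t\le1$.

On the kernel of $\Pi$ we have $R=O(N^{-a})$. Since $R=\Lambda_1^{n_0T}$ and $n_0T\le C\log N$, the spectral radius of $\Lambda_1$ on the kernel is at most $e^{-c}$. By Lemma \ref{l:rank}(a) its powers there are uniformly bounded. For later use we record the consequence
\begin{equation}\label{e:alltimes}
\|\cP_nF\|\le Ce^{-(\gamma-C/N)n}\|F\|\qquad(n=0,1,2,\dots).
\end{equation}

\textit{The action on $\Ran\Pi$.} We apply $\Pi$ to Lemma \ref{l:eigen} with $t=1$. Proposition \ref{p:smooth} gives $\Lambda_{s_0+2}E_{k,1}=O(N^{-3/2})$. Since $\Lambda_{s_0+2}$ is close to the identity on $\Ran\Pi$, it follows that $\Pi E_{k,1}=O(N^{-3/2})$. The operator $\int_0^1\Lambda_s\,ds$, defined pointwise, commutes with $R$ and hence with $\Pi$. It equals $1+O(1/N)$ on $\Ran\Pi$. Therefore
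\begin{equation}\label{e:reduced}
\Lambda_1\Pi\Psi_k=\Pi\Psi_k+N^{-1}\,\Pi(2N\Theta_k)+O(N^{-3/2}).
\end{equation}
The symmetry of $L$ and the formula for $L(\ph_k\ph_l)$ give
\[
\av{\ph_n\nabla\ph_k\cdot\nabla\ph_l}=(\lambda_k+\lambda_l-\lambda_n)\av{\ph_n\ph_k\ph_l}\qquad(k,l,n\ge0).
\]
We differentiate $\Theta_k$ at $m=\rho$, using this identity, $\rho(\ph_k)=0$ and $\rho(\ph)=1/\av{\ph}$. For $y\in G$ we find that $\sD_j(2N\Theta_k)(y)$ equals
\[
h_k=2\av{\ph}\bigl(\lambda_0\av{\ph^3}\,\ph_k-\nabla\ph_k\cdot\nabla\ph+2\lambda_1\av{\ph^2\ph_k}\,\ph\bigr),
\]
up to an error of oscillation at most $C(|m_y-\rho|_{BL}+1/N)$. Moreover
\[
\ell_l(\ph)=-\frac{\av{\ph_l}}{\av{\ph}},\qquad
\ell_l(\nabla\ph_k\cdot\nabla\ph)=\lambda_0\av{\ph\ph_k\ph_l}-\lambda_1\av{\ph^2\ph_k}\frac{\av{\ph_l}}{\av{\ph}},
\]
so that $\ell_l(h_k)=M_{kl}$. Lemma \ref{l:rank}(c) now gives $\Pi(2N\Theta_k)=\sum_lM_{kl}\Pi\Psi_l+O(N^{-a})$.

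By \eqref{e:reduced}, the matrix of $\Lambda_1$ on $\Ran\Pi$ is the transpose of $1+N^{-1}(M+o(1))$. Its spectral radius is $1+(c_*+o(1))/N$, which exceeds $e^{-c}$. It is therefore the spectral radius of $\Lambda_1$ both on the whole space and on the symmetric functions. These two radii are $e^{\gamma-\gamma_N}$ and $e^{\gamma-\gamma_N^s}$.
\end{proof}

\begin{remark}
\text{ }
\begin{enumerate}
\item For Brownian motion in $(0,1)$ we have $\ph_k(z)=\sqrt2\sin((k+1)\pi z)$, $\lambda_0=\pi^2/2$ and $\av{\ph_1}=0$. Also $\av{\ph}=2\sqrt2/\pi$ and $\av{\ph^3}-\av{\ph\ph_1^2}=8\sqrt2/(15\pi)$. Hence $c_*=32/15$. In particular the order $1/N$ of the correction cannot be improved in general.
\item If $\lambda_1$ is simple, then $\Ran\Pi$ is one-dimensional. So for large $N$ the leading non-zero eigenvalue of the system is real and simple, and the rest of the non-zero spectrum decays at a rate at least $\lambda_1-\lambda_0+c$. For a prescribed jump distribution, the reality of this eigenvalue is the subject of \cite[Question 1]{BaP1}.
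\item For Brownian motion in a convex domain, the fundamental gap theorem \cite{AC} and Theorem \ref{t:gap} give $\lim_N\gamma_N\ge3\pi^2/(2\operatorname{diam}(D)^2)$.
\end{enumerate}
\end{remark}

\section{Rate of Convergence: Cutoff}
The gap describes the limit $t\to\infty$ with $N$ fixed. Our second main theorem gives bounds for all times.

\begin{theorem}\label{t:cutoff}
There is $C=C(D,U)$ such that for all large $N$ and all $t\ge0$
\[
1-\frac{Ce^{2\gamma t}}{N}\le\sd^s_N(t)\le C\sqrt N\,e^{-(\gamma-C/N)t},\qquad \sd_N(t)\le CN\,e^{-(\gamma-C/N)t}.
\]
In particular, with $t_N$ as in \eqref{e:intro2}, we have for every $s\ge0$
\[
\liminf_{N\to\infty}\sd^s_N(t_N-s)\ge1-Ce^{-2\gamma s},\qquad \limsup_{N\to\infty}\sd^s_N(t_N+s)\le Ce^{-\gamma s}.
\]
\end{theorem}
\begin{proof}
By Lemma \ref{l:crude}(c) and \eqref{e:alltimes},
\[
\osc\cP_{n+2}F\le CNe^{-(\gamma-C/N)n}\|F\| .
\]
Both distances are non-increasing in $t$, so this gives the bound on $\sd_N$. For symmetric $F$ we replace $F$ by $\cP_{s_0}F$ and use Proposition \ref{p:smooth}. This gives the upper bound on $\sd_N^s$.

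For the lower bound fix $z\in D$ with $\ph_1(z)\ne0$, and start from $x=(z,\dots,z)$. Put $\Phi(y)=\sqrt N\,m_y(\ph_1)/m_y(\ph)$. Then $|\Phi|\le C\sqrt N$ everywhere, and $|\Phi(x)|\ge c\sqrt N$. For $y\in B\cup\{x\}$ the function $f=\ph_1-e^{-\gamma}N^{-1/2}\Phi(y)\ph$ is bounded and satisfies $m_yP_1f=0$. Under $\PP_y$ we have
\[
\Phi(X_1)-e^{-\gamma}\Phi(y)=\frac{\sqrt N\,A_1^{-1}m_1(f)}{A_1^{-1}m_1(\ph)} .
\]
By Lemma \ref{l:mom}, the numerator is bounded in $L^2$ and the denominator is at least $c$ w.o.p. So the left side is bounded in $L^2(\PP_y)$. By Lemma \ref{l:enter}, $X_n\in B$ w.o.p., uniformly in $n\ge1$. Summing a geometric series, we obtain
\[
\|\Phi(X_n)-e^{-\gamma n}\Phi(x)\|_{L^2(\PP_x)}\le C\qquad\text{for all }n.
\]
Letting $n\to\infty$ shows that $\pi_N(\Phi^2)\le C$. By Chebyshev's inequality, the symmetric set $\{|\Phi|\ge e^{-\gamma n}|\Phi(x)|/2\}$ has probability at least $1-Ce^{2\gamma n}/N$ under the law of $X_n$, and at most $Ce^{2\gamma n}/N$ under $\pi_N$. We take $n=\lceil t\rceil$.
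\end{proof}

\section{Labelled Particles}
If the initial law is exchangeable, then the total variation distance from $\pi_N$ on $D^N$ equals the distance between the laws of the empirical measures. The starting point used for the lower bound above is exchangeable. So the labelled system also has a cutoff at $t_N$ when the worst case is taken over exchangeable initial laws. For arbitrary initial configurations, Theorem \ref{t:cutoff} only places its mixing time between $t_N-O(1)$ and $2t_N+O(1)$, because Proposition \ref{p:smooth} uses symmetry. A single particle forgets its starting point at the faster rate $\lambda_1$, which suggests that the lower value is correct. We have not proved this.

\medskip
\noindent\textbf{Open Problem:} Show that $\sd_N$ has a cutoff at $t_N$.

\end{document}
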